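# Optimal Stopping in Random Order: On the Complexity of the Prophet Secretary Problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sellers and platforms often know a good deal about each prospect but cannot control the order in which prospects appear. The prophet secretary problem models this situation: independent values with known distributions arrive in uniformly random order, and at most one can be accepted. The optimal policy solves a dynamic program with exponentially many states. Computing it is known to be #P-hard, and the known approximation scheme is polynomial only when the accuracy is fixed.

We settle both the exact and the approximate complexity of the problem. Computing the optimal policy is PSPACE-complete. Nevertheless, a randomized policy earns a $1-\varepsilon$ fraction of the online optimum in time polynomial in the input size and $1/\varepsilon$, for arbitrary finitely supported distributions. Both results treat an item as an update of the continuation value. The hardness proof encodes a computation in the effects of swapping adjacent updates. The algorithm uses an order-free lower bound on the continuation value to screen out all but logarithmically many decisions.

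## 1 Introduction

A decision maker who must accept or reject each offer on the spot compares it with the value of waiting. If the arrival order is known, or the offers are identically distributed, backward induction finds this value in $n$ steps. If heterogeneous offers arrive in random order, the value of waiting depends on which offers are still to come.

For example, suppose item A is worth 4, item B is worth 10 or 0 with equal probability, and item C is worth 2. When A arrives second, it should be accepted if C remains and rejected if B remains. The same value in the same position calls for different decisions. With $n$ items, there are $2^n$ possible sets of remaining items.

Is this exponential dependence unavoidable? We show that exact optimization is as hard as any problem solvable in polynomial space, while any inverse-polynomial accuracy can be reached in polynomial time.

### 1.1 Model Description

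There are $n$ items with independent nonnegative values and known distributions. They arrive in uniformly random order, and each reveals its identity and value on arrival. A policy accepts at most one item and cannot recall a rejected one. Our benchmark is the *online optimum*, the largest expected value that any such policy obtains.

### 1.2 Main Contributions

**Exact optimization is PSPACE-complete.** Theorem 1 shows that it is PSPACE-complete to compare the online optimum with a given number, and also to decide whether the first arrival should be accepted. This strengthens the #P-hardness theorem of Teng and Yang (2026) to a complete classification.

**A fully polynomial approximation scheme.** Theorem 2 gives a randomized policy that earns a $1-\varepsilon$ fraction of the online optimum in time polynomial in the input size and $1/\varepsilon$. It also gives a fully polynomial randomized approximation scheme (FPRAS) for the optimal value. The main step is structural (Proposition 1). An explicit test flags every arrival that the optimal policy would accept, and with high probability only logarithmically many arrivals are flagged before that policy stops.

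### 1.3 Connection to an open problem in prophet inequalities

Dütting et al. (2023) studied the prophet secretary problem against the online optimum and obtained a polynomial-time approximation scheme. Its running time is not polynomial in $1/\varepsilon$. Teng and Yang (2026) then proved #P-hardness of exact optimization. To our knowledge these are the best previous results. They leave open both the complexity class of the problem and the existence of a fully polynomial scheme.

Our starting point is the analysis of sequential offering by Ma, Ma, and Romero (2026), where the order is chosen and the question is when a greedy order is optimal. They represent each worker by a monotone, 1-Lipschitz update of one continuation value, and compare orders by swapping adjacent updates. They also convert convex updates back into distributions, and show that Logistic costs make every swap neutral, which gives a closed-form value.

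We carry this viewpoint to random order. In Section 3 we design the updates so that adjacent swaps have prescribed effects. In Section 4 we use an inequality version of the closed form that holds for all distributions.

### 1.4 Further Related Work

**Prophet benchmarks.** Esfandiari et al. (2017) introduced the prophet secretary problem. Most later work compares policies with the expected maximum; see Correa, Saona, and Ziliotto (2021) and Chen et al. (2025). Lemma 5 below uses the differential equation for stopping with Poisson arrivals (Karlin 1962), together with exponential thinning of the kind used by Lee and Singla (2018) and Chen et al. (2025). We do not claim those ideas as new.

**Online benchmarks.** Choosing the best order is NP-hard (Agrawal, Sethuraman, and Zhang 2020) and admits an efficient approximation scheme (Segev and Singla 2021). Papadimitriou et al. (2021) proved PSPACE-hardness for online stochastic matching, where many selections interact. Our hardness result needs only one selection.

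**Simulation of dynamic programs.** Sampling methods for large dynamic programs include those of Kearns, Mansour, and Ng (2002) and Goldberg and Chen (2018). Neither is polynomial in both the horizon and the accuracy. The estimator in Lemma 6 is the multilevel Picard method of E et al. (2019), which Beck et al. (2023) applied to Bellman equations. Its cost is exponential in the depth of the recursion. Our contribution is to make that depth logarithmic.

## 2 The Model

Item $i\in[n]$ has a value $X_i\ge0$, and the values are independent. Each distribution is given as a finite list of rational values and probabilities, written in binary. Randomized algorithms may sample exactly from rational distributions, which takes expected polynomial time with fair coins. Logarithms are natural unless a base is shown.

The *update* of item $i$ is
$$T_i(z)=\mathbb E\max\{X_i,z\}=z+\mathbb E(X_i-z)^+ .$$
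Let $V(S)$ be the optimal expected reward when the items in $S$ have yet to arrive. Backward induction gives
$$V(\emptyset)=0,\qquad V(S)=\frac1{|S|}\sum_{i\in S}T_i\big(V(S\setminus\{i\})\big).\tag{1}$$
We write $\mathsf{OPT}=V([n])$.

By *the optimal policy* we mean the rule that accepts a value $x$ exactly when $x\ge V(S)$, where $S$ is the set remaining after that arrival. It accepts the last item if it gets that far. The function $V$ is nondecreasing under inclusion, because a policy can ignore an item.

The following standard correspondence is the finite-support form of the effective-cost representation used by Ma, Ma, and Romero.

**Lemma 1.** *Every update is convex, nondecreasing and 1-Lipschitz. Conversely, let $T:[0,\infty)\to\mathbb R$ be convex and piecewise linear with finitely many pieces, with slopes in $[0,1]$ and $T(z)=z$ for large $z$. Then $T$ is the update of a nonnegative random variable supported on $0$ and the breakpoints of $T$.*

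*Proof.* The first three properties hold for $z\mapsto\max\{x,z\}$ and are preserved by expectation. For the converse, let $X\ge0$ have the right derivative of $T$ as its distribution function. Then $T(z)$ and $\mathbb E\max\{X,z\}$ have the same right derivative and agree for large $z$, so they are equal. ∎

## 3 Hardness of Exact Optimization

We first show that an item can be made to apply a different function in each position. We then use adjacent swaps to compute quadratic functions of the remaining set. Finally, we use the earlier positions to evaluate quantifiers.

### 3.1 Prescribing the Updates

A *program* is an array $(f_{i,k})_{i,k\in[n]}$ in which each $f_{i,k}$ is the maximum of at most two affine functions with rational coefficients and nonnegative slopes. We call $k$ the *level*. The program defines
$$D(\emptyset)=0,\qquad D(S)=\frac1{|S|}\sum_{i\in S}f_{i,|S|}\big(D(S\setminus\{i\})\big).\tag{2}$$

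Unlike (1), this recursion lets an item act differently at different levels. However, if all items are nearly identical, then $V(S)$ nearly depends on $|S|$ alone. The continuation value itself then tells an item its level.

**Lemma 2.** *Given a program, one can compute in polynomial time an instance with $n$ items and rationals $v,\delta>0$ such that*
$$\left|\frac{\mathsf{OPT}-v}{\delta}-D([n])\right|\le\frac18 .$$

*Proof.* Choose an integer $M\ge2$ such that all slopes are at most $M-1$ and all $|f_{i,k}(0)|\le M$. Put $R=(2M)^n$ and $\xi=1/(8R^2)$. Let $\tilde f_{i,k}(z)=f_{i,k}(z)+\xi z$, whose slopes lie in $[\xi,M]$, and let $\tilde D$ be the corresponding solution of (2).

Induction gives $|\tilde D(S)|\le(2M)^{|S|}\le R$. The largest value $e_k$ of $|\tilde D(S)-D(S)|$ over $|S|=k$ satisfies $e_k\le Me_{k-1}+\xi R$. Hence $e_n\le\xi R^2=1/8$.

Set $\beta=\xi/(2M)$ and $t_k=\beta^{2(n-k)}$ for $0\le k\le n$. Define
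$$v_0=0,\qquad v_1=1,\qquad v_{k+1}-v_k=t_k(v_k-v_{k-1})\quad(1\le k<n).$$
The smallest gap is $g=v_n-v_{n-1}$. Let $\delta_0=t_0g/(2M+R)$ and $\delta_k=\beta t_k\delta_{k-1}$, and put
$$P_{i,k}(y)=v_k+\delta_k\,\tilde f_{i,k}\!\left(\frac{y-v_{k-1}}{\delta_{k-1}}\right),\qquad T_i(y)=\max\Big\{y,\ \max_kP_{i,k}(y)\Big\}.$$
The slopes of $P_{i,k}$ lie in $[\xi\beta t_k,M\beta t_k]\subseteq[2t_{k-1},t_k/2]$. By Lemma 1, $T_i$ is the update of a distribution with at most $2n+1$ support points. All these numbers have polynomial bit length.

We claim that $T_i(y)=P_{i,k}(y)$ whenever $|y-v_{k-1}|\le R\delta_0$. The definition of the gaps gives
$$v_k-v_j\ge t_j(v_{k-1}-v_{j-1})\quad(j<k),\qquad v_j-v_k\le t_{j-1}(v_{j-1}-v_{k-1})\quad(j>k).$$
Also $|P_{i,j}(v_{j-1})-v_j|\le M\delta_0$ for every $j$. Using the upper slope bound when $j<k$ and the lower one when $j>k$, we obtain
$$P_{i,j}(v_{k-1})\le v_k+M\delta_0-t_0g\qquad(j\ne k).$$
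The identity function obeys the same bound, since $v_{k-1}\le v_k-g$. At $v_{k-1}$, therefore, $P_{i,k}$ exceeds every competitor by at least $t_0g-2M\delta_0=R\delta_0$. The difference of two nondecreasing 1-Lipschitz functions is 1-Lipschitz, which proves the claim.

Induction in (1) now gives $V(S)=v_{|S|}+\delta_{|S|}\tilde D(S)$ for all $S$. Take $v=v_n$ and $\delta=\delta_n$. ∎

### 3.2 Adjacent Swaps

In a random order, the two arrangements of an adjacent pair are equally likely. We choose functions whose individual effects cancel under this swap, so that only the interaction of two specified items survives.

**Lemma 3.** *Let $(u_e,w_e)$, $e\in[r]$, be pairs of distinct items with integer weights $c_e$. Let $2r\le m\le n$, and let $\zeta\in(0,1/r]$ be rational. One can define levels $1,\dots,m$ of a program in polynomial time so that every set $S$ of size $m$ satisfies*
$$\Big|D(S)-\sum_{e}c_e\mathbf 1\{u_e,w_e\in S\}\Big|\le2r\zeta\sum_e|c_e| .$$

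*Proof.* Put $\alpha_e=m(m-1)c_e/\zeta$ and define
$$f_{i,2e-1}(z)=z+\alpha_e\mathbf 1\{i=u_e\},\qquad f_{i,2e}(z)=\big(1+\zeta\mathbf 1\{i=w_e\}\big)z-\alpha_e\mathbf 1\{i=u_e\}.$$
For $2r<k\le m$, let $f_{i,k}(z)=z$. These functions are affine, so
$$D(S)=\mathbb E\big[f_{i_m,m}\circ\cdots\circ f_{i_1,1}(0)\big]$$
for a uniformly random ordering $(i_1,\dots,i_m)$ of $S$.

Levels $2e-1$ and $2e$ compose to an affine map with slope $1+\zeta\mathbf 1\{i_{2e}=w_e\}$ and intercept
$$\alpha_e\big(\mathbf 1\{i_{2e-1}=u_e\}-\mathbf 1\{i_{2e}=u_e\}\big)+\alpha_e\zeta\,\mathbf 1\{i_{2e-1}=u_e,\ i_{2e}=w_e\}.\tag{3}$$
The full composition at $0$ is the sum over $e$ of this intercept multiplied by
$$\Pi_e=\prod_{e'>e}\big(1+\zeta\mathbf 1\{i_{2e'}=w_{e'}\}\big)\in[1,1+2r\zeta].$$

Swapping $i_{2e-1}$ and $i_{2e}$ preserves $\Pi_e$ and negates the first term of (3). That term therefore contributes zero in expectation. The event in the second term has probability $\mathbf 1\{u_e,w_e\in S\}/(m(m-1))$, and the bound follows. ∎

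### 3.3 PSPACE-Completeness

We reduce from deciding the truth of a quantified Boolean formula $\Phi=Q_1x_1\cdots Q_sx_s\,\varphi(x)$, which is PSPACE-complete (Stockmeyer and Meyer 1973). A program can form the conjunction $(a+b-1)^+$ of two bits. To obtain disjunctions, we arrange that each sum has at most one nonzero term.

**Lemma 4.** *Given $\Phi$, one can construct in polynomial time an integer polynomial $H$ of degree at most two in $N\ge2$ bits, and functions $\phi_1,\dots,\phi_N$, each equal to $z$, $z^+$ or $(z-1)^+$, with the following property. Define $A$ on bit strings $p$ by*
$$A(p)=1-H(p)\quad(|p|=N),\qquad A(p)=\phi_j(A(p0))+\phi_j(A(p1))\quad(|p|=j-1).$$
*Then the value of $A$ on the empty string is the truth value of $\Phi$.*

*Proof.* A *transcript* consists of $s$ rounds of three bits $(y_j^0,y_j^1,x_j)$. The bit $y_j^b$ is a claim about the truth value of the residual formula after fixing $x_1,\dots,x_{j-1}$ and setting $x_j=b$. Put $y_0=1$ and $y_j=y_j^{x_j}$.

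Round $j$ is *consistent* if $y_{j-1}$ equals $y_j^0\wedge y_j^1$ when $Q_j=\forall$, or $y_j^0\vee y_j^1$ when $Q_j=\exists$. A transcript is *valid* if all rounds are consistent and $y_s=\varphi(x)$.

Build a NAND circuit that checks validity, and append one bit per gate to the transcript. Let $N$ be the total number of bits. For a gate with inputs $a,b$ and output bit $o$, the penalty of Rosenberg (1975),
$$ab+(3-2a-2b)(1-o),$$
is zero if $o$ is correct and is a positive integer otherwise. Let $H$ be the sum of these penalties, plus one minus the circuit's output bit. Then $H\ge0$, with equality exactly when the transcript is valid and all gate bits are correct.

Set $\phi_N(z)=z^+$. For $0\le j<N$, set $\phi_j(z)=(z-1)^+$ if bit $j+1$ is one of $x_1,\dots,x_s$, and $\phi_j(z)=z$ otherwise. Write $\bar A(p)=\phi_{|p|}(A(p))$. On full strings, $\bar A=\mathbf 1\{H=0\}$.

Suppose $p$ consists of exactly $j$ rounds. We claim that $\bar A(p)=1$ if these rounds are consistent and $y_j$ is the truth value of the residual formula, and that $\bar A(p)=0$ otherwise. For $j=s$, this holds because the correct gate bits are unique.

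Assume the claim for $j$, and let $p$ have $j-1$ rounds. Then $\bar A(p)$ is the sum, over $(y_j^0,y_j^1)$, of the conjunction of the two values obtained for $x_j=0$ and $x_j=1$. Only the truthful pair can contribute. It contributes 1 exactly when the first $j$ rounds are consistent. For the truthful pair, consistency of round $j$ says that $y_{j-1}$ is truthful. This proves the claim.

The lemma is the case $j=0$, since $\phi_0$ is the identity. ∎

**Theorem 1.** *Given a prophet secretary instance and a rational $\theta$, deciding whether $\mathsf{OPT}\ge\theta$ is PSPACE-complete. So is deciding whether it is optimal to accept a given first arrival with a given value.*

*Proof.* Let $Q$ be the product of the denominators in the input. By (1), $V(S)\,|S|!\,Q^{|S|+1}$ is an integer of polynomial length. Evaluating (1) depth first therefore takes polynomial space, so both problems are in PSPACE.

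For hardness, apply Lemma 4. Create two items $(j,0)$ and $(j,1)$ for each bit $j\in[N]$, along with dummy items specified below. For a string $p$, let $S_p$ contain every item except $(j,1-p_j)$ for $j\le|p|$.

Each monomial of $1-H$ can be viewed as a function of two distinct bits, and hence as a sum of indicators of their joint values. So for full strings $p$ we can write
$$1-H(p)=\sum_{e=1}^rc_e\mathbf 1\{u_e,w_e\in S_p\}$$
with $u_e\ne w_e$ and polynomially many terms. Use $2r$ dummy items. Then $n=2N+2r$, and a full string $p$ has $|S_p|=m:=N+2r$.

Define levels $1,\dots,m$ by Lemma 3, with $\zeta$ small enough that the error is at most $2^{-N}/8$. For $j\in[N]$ and $k=n-j+1$, let $f_{i,k}=k\phi_j$ if $i\in\{(j,0),(j,1)\}$, and let $f_{i,k}=0$ otherwise. Then (2) gives
$$D(S_p)=\phi_j(D(S_{p0}))+\phi_j(D(S_{p1}))\qquad(|p|=j-1).$$
This is the recursion for $A$. Each step at most doubles the error, so $D([n])$ is within $1/8$ of the truth value of $\Phi$.

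Apply Lemma 2 and set $\theta=v+\delta/2$. Then $\mathsf{OPT}>\theta$ if $\Phi$ is true, and $\mathsf{OPT}<\theta$ if it is false.

For the second problem, add an item of deterministic value $\theta$. When it arrives first, accepting it is optimal exactly when $\Phi$ is false. PSPACE is closed under complement, so this problem is also PSPACE-hard. ∎

The gap in this reduction is exponentially small. The next section shows that an inverse-polynomial relative gap is impossible unless $\mathrm{BPP}=\mathrm{PSPACE}$.

## 4 Fully Polynomial Guarantees

For rational $0<\eta\le1/4$, call an instance *$\eta$-standard* if
$$0\le X_i\le2,\qquad \mathbb P(X_i=2)\ge\eta\quad(i\in[n]),\qquad \mathsf{OPT}\le1 .$$
We work with such an instance until Section 4.4, where the assumption is removed. Write $L=\log(2n/\eta)$.

### 4.1 An Order-Free Lower Bound

For $S\subseteq[n]$ and $y\ge0$, define
$$\Lambda_S(y)=\sum_{i\in S}\mathbb P(X_i>y),\qquad G_S(y)=\sum_{i\in S}\mathbb E(X_i-y)^+=\int_y^\infty\Lambda_S(t)\,dt .$$
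If $S\ne\emptyset$, then $\eta\le G_S\le2n$ on $[0,1]$, and we set
$$I_S(x)=\int_0^x\frac{dy}{G_S(y)}\qquad(0\le x\le1).$$

For standard Logistic costs, the order-independent value $V$ of Ma, Ma, and Romero satisfies $\int_0^V dy/\sum_ie^{u_i-y}=1$, where the $u_i$ are the workers' net values. The next lemma is a one-sided counterpart for general distributions in random order.

**Lemma 5.** *For every nonempty $S$, we have $I_S(V(S))\ge1$.*

*Proof.* Let $w$ solve $w'(t)=-G_S(w(t))$ on $[0,1]$ with $w(1)=0$. A solution exists because $G_S$ is Lipschitz. Put
$$Q_i(t)=\int_0^t\mathbb P(X_i>w(s))\,ds,\qquad Q=\sum_{i\in S}Q_i .$$

A policy can attach sorted uniform samples from $[0,1]$ to successive arrivals. The items then have independent uniform arrival times. If item $i$ arrives at time $t$ with $X_i>w(t)$, mark it with probability $e^{-Q_i(t)}$. Accept the first marked item.

Item $i$ is marked before time $t$ with probability $1-e^{-Q_i(t)}$, independently of the other items. The expected reward is therefore
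$$\int_0^1e^{-Q}\sum_{i\in S}\mathbb E\big[X_i\mathbf 1\{X_i>w\}\big]dt=\int_0^1e^{-Q}\big(G_S(w)+wQ'\big)dt=-\int_0^1(we^{-Q})'dt=w(0).$$
Hence $w(0)\le V(S)\le1$. Since $\frac{d}{dt}I_S(w(t))=-1$, we have $I_S(w(0))=1$. ∎

Let $\hat I_S(x)$ be the left Riemann sum for $I_S(x)$ with $\lceil5/\eta\rceil$ equal steps. The integrand is monotone and at most $1/\eta$, so the error is at most $1/5$. An arrival of value $x$ that leaves the set $S$ is a *candidate* if
$$S=\emptyset,\qquad\text{or}\qquad x>1,\qquad\text{or}\qquad \hat I_S(x)\ge3/4 .$$
This test takes time polynomial in the input size and $1/\eta$.

For the analysis, define $\ell(S)$ by $I_S(\ell(S))=1/2$, and set $\ell(\emptyset)=0$. Then $\ell$ is nondecreasing under inclusion, and Lemma 5 gives $\ell\le V$. We record two consequences of the definitions and Lemma 5.

- The optimal policy accepts only candidates.
- A candidate that leaves a nonempty set $S$ has value greater than $\ell(S)$.

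### 4.2 The Optimal Policy Meets Few Candidates

The argument compares how fast $\ell$ and $V$ fall as items depart. If candidates are frequent, then $\ell$ must fall quickly. But $V$ is unlikely to fall quickly while the optimal policy is still waiting, and on a suitable logarithmic scale $\ell$ can outrun $V$ by at most $L$ in total.

**Proposition 1.** *There is an absolute constant $C$ such that, from any nonempty starting set, the optimal policy accepts one of the first $CL$ candidates with probability at least $1-4\eta$.*

*Proof.* Give the items of the starting set independent uniform arrival times in $(0,1)$. Let $S_j$ be the set arriving after time $1-2^{-j}$. *Phase* $j\ge0$ consists of the items $A_j=S_j\setminus S_{j+1}$. Let $\mathcal F_j$ record the identities, times and values of the arrivals before phase $j$. Given $\mathcal F_j$, the order of $S_j$ is uniform, and $S_{j+1}$ is a uniformly random subset of $S_j$.

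Let $Y$ be the value accepted by the optimal policy, and let $K$ be the phase in which it is accepted. Write
$$V_j=V(S_j),\qquad \ell_j=\ell(S_j),\qquad \lambda_j=\Lambda_{S_j}(\ell_j).$$
The event $\{K\ge j\}$ belongs to $\mathcal F_j$. On this event, $S_j\ne\emptyset$ and $\mathbb E[Y\mid\mathcal F_j]=V_j$.

For nonempty $S_j$,
$$\frac{\lambda_j}2=\int_0^{\ell_j}\frac{\lambda_j}{G_{S_j}}\le\int_0^{\ell_j}\frac{\Lambda_{S_j}}{G_{S_j}}=\log\frac{G_{S_j}(0)}{G_{S_j}(\ell_j)}\le L.\tag{4}$$
For empty $S_j$ we have $\lambda_j=0$. So $\lambda_j\le2L$ always.

*Step 1: each phase splits the remaining probability mass evenly.* Define
$$B_j=\sup_{y\ge0}\Big\{\big|\Lambda_{A_j}(y)-\Lambda_{S_{j+1}}(y)\big|-\tfrac12\Lambda_{S_j}(y)\Big\}\ge0 .$$
Rearranging gives, at every $y\ge0$,
$$\Lambda_{S_{j+1}}\le\tfrac34\Lambda_{S_j}+\tfrac12B_j,\qquad \Lambda_{A_j}\le3\Lambda_{S_{j+1}}+2B_j.\tag{5}$$

The vectors $(\mathbb P(X_i>y))_{i\in S_j}$ form a chain that contains zero. Join consecutive vectors by segments. For each integer $k$ in range, let $q^k$ be the point on this path whose coordinates sum to $k$. If $\Lambda_{S_j}(y)\in[k,k+1)$, the vector for $y$ is within $\ell_1$-distance 1 of $q^k$. Thus
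$$B_j\le1+\max_k\Big\{\Big|\sum_i\sigma_iq^k_i\Big|-\frac k2\Big\},$$
where the independent uniform signs $\sigma_i$ indicate membership in $A_j$. Since $\sum_i(q_i^k)^2\le k$, we have $\mathbb E\exp(\frac12|\sum_i\sigma_iq_i^k|)\le2e^{k/8}$. Consequently,
$$\mathbb E[e^{B_j/2}\mid\mathcal F_j]\le2e^{1/2}\sum_{k\ge0}e^{-k/8}\le30.\tag{6}$$

*Step 2: neither $V$ nor $\ell$ falls quickly.* Put
$$h_j=\min_{y\ge0}\{y+2G_{S_j}(y)\}.$$
This sequence is nonincreasing, and $h_j\le2$. We claim that on $\{K\ge j\}$,
$$h_j-V_j\ \ge\ \mathbb E[(Y-V_j)^+\mid\mathcal F_j]\ \ge\ \eta.\tag{7}$$

To see the first inequality, note that $G_{S_j}(y)\ge\mathbb E[(Y-y)^+\mid\mathcal F_j]$. If $y\ge V_j$, the middle term of (7) is therefore at most $G_{S_j}(y)+y-V_j$. If $y<V_j$, both the middle term and $V_j-y$ are at most $G_{S_j}(y)$. In either case the middle term is at most $y+2G_{S_j}(y)-V_j$. The second inequality holds because the next arrival has value 2 with probability at least $\eta$, and is then accepted.

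For $j<K$, define the nonnegative quantities
$$a_j=\log\frac{h_j-\ell_{j+1}}{h_j-\ell_j},\qquad b_j=\log\frac{h_j-V_{j+1}}{h_j-V_j}.$$
On $\{K\ge j\}$, the variable $Y-V_j$ has conditional mean zero, so (7) gives
$$\mathbb E[(V_j-V_{j+1})\mathbf 1\{K>j\}\mid\mathcal F_j]=\mathbb E[(V_j-Y)\mathbf 1\{K>j\}\mid\mathcal F_j]\le\mathbb E[(V_j-Y)^+\mid\mathcal F_j]\le h_j-V_j .$$
It follows that
$$\mathbb E[e^{b_j}\mathbf 1\{K>j\}\mid\mathcal F_j]\le2.\tag{8}$$

To pass from $V$ to $\ell$, let $\rho_j=(h_j-\ell_j)/(h_j-V_j)$ for $j\le K$. By (7), $1\le\rho_j\le2/\eta$. The ratio $(h-\ell)/(h-V)$ is nonincreasing in $h$ when $\ell\le V<h$. Hence, for $j<K$,
$$\rho_{j+1}\ge\frac{h_j-\ell_{j+1}}{h_j-V_{j+1}}=\rho_je^{a_j-b_j}.$$
Multiplying these inequalities yields
$$\sum_{j<K}a_j\le L+\sum_{j<K}b_j.\tag{9}$$

*Step 3: frequent candidates force $\ell$ to fall.* We show that, for an absolute constant $C_1$,
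$$\lambda_j\le C_1(1+B_j+a_j)\qquad(j<K).\tag{10}$$
We may assume that $\lambda:=\lambda_j\ge\max\{1,4B_j\}$. Write $G=G_{S_j}$, $\tilde G=G_{S_{j+1}}$ and $\gamma=G(\ell_j)$.

For $y\le\ell_j$ we have $\Lambda_{S_j}(y)\ge\lambda$, so (5) gives $\Lambda_{S_{j+1}}(y)\le\frac78\Lambda_{S_j}(y)$. Integrating from $y$ to $\ell_j$, we get
$$G(y)\ge\gamma+\lambda(\ell_j-y),\qquad \tilde G(y)\le\gamma+\tfrac78\big(G(y)-\gamma\big).\tag{11}$$
The second bound and the inequality $1/(1-x)\ge1+x$ imply
$$\frac1{\tilde G}\ge\frac9{8G}-\frac{\gamma}{8G^2}\qquad\text{on }[0,\ell_j].$$
The first bound in (11) gives $\int_0^{\ell_j}\gamma/G^2\le1/\lambda$.

Let $u=\int_{\ell_{j+1}}^{\ell_j}dy/G(y)$. Integrating the last display over $[0,\ell_{j+1}]$ gives
$$\frac12\ge\frac98\Big(\frac12-u\Big)-\frac1{8\lambda},\qquad\text{that is,}\qquad \lambda u\ge\frac{\lambda-2}{18}.$$
On the other hand, (11) and $h_j-\ell_j\le2\gamma$ give
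$$\lambda u\le\log\Big(1+\frac{\lambda(\ell_j-\ell_{j+1})}{\gamma}\Big)\le\log(2\lambda)+\log\Big(1+\frac{\ell_j-\ell_{j+1}}{2\gamma}\Big)\le\log(2\lambda)+a_j .$$
Since $\log(2\lambda)\le\lambda/36+4$, these two bounds prove (10).

*Step 4: counting.* Let $N_j$ be the number of items in $A_j$ whose value exceeds $\ell_{j+1}$. By monotonicity of $\ell$, this counts every candidate of phase $j$, except possibly the very last arrival. Given $\mathcal F_j$ and $S_{j+1}$, the variable $N_j$ is a sum of independent indicators with total mean $\mu_j=\Lambda_{A_j}(\ell_{j+1})$. Therefore
$$\mathbb E[e^{N_j-2\mu_j}\mid\mathcal F_j]\le1.\tag{12}$$

Let $J=\lceil\log_2(n/\eta)\rceil\le2L$. With probability at least $1-\eta$, the set $S_J$ is empty, and so $K<J$.

By (6), (8) and (12), each of the following is a nonnegative supermartingale in $k$ that starts at 1:
$$30^{-k}e^{\sum_{j<k}B_j/2},\qquad 2^{-k}e^{\sum_{j<k}b_j}\mathbf 1\{K\ge k\},\qquad e^{\sum_{j<k}(N_j-2\mu_j)}.$$
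By the maximal inequality, each stays below $1/\eta$ for all $k$ with probability at least $1-\eta$. So with probability at least $1-4\eta$,
$$K<2L,\qquad \sum_{j\le K}B_j=O(L),\qquad \sum_{j<K}b_j=O(L),\qquad \sum_{j\le K}N_j\le L+2\sum_{j\le K}\mu_j,$$
with absolute implied constants.

On this event, (9) and (10) give $\sum_{j<K}\lambda_j=O(L)$, and (4) gives $\lambda_K+\lambda_{K+1}\le4L$. Finally, (5) gives $\mu_j\le3\lambda_{j+1}+2B_j$. The number of candidates through phase $K$ is thus at most $1+\sum_{j\le K}N_j=O(L)$. ∎

### 4.3 Estimating Continuation Values

A *transition* from $S$ simulates arrivals from $S$ until the first candidate. It returns that candidate's value $X$ and the remaining set $S'$. From the empty set it returns $(0,\emptyset)$. Because the optimal policy rejects all other arrivals, $V(S)=\mathbb E\max\{X,V(S')\}$.

Truncate this recursion by setting
$$F_0(S)=0,\qquad F_d(S)=\mathbb E\max\{X,F_{d-1}(S')\}.$$
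Induction on $d$ shows that $F_d\le V$. It also shows that $F_d(S)$ is at least the expected reward that the optimal policy collects from the first $d$ candidates. Since values are at most 2, Proposition 1 gives
$$0\le V(S)-F_d(S)\le8\eta\qquad\text{for }d\ge CL.\tag{13}$$

Plain nested sampling would take polynomially many samples at each of the $d$ levels, which is too slow. The multilevel Picard method pays only a constant factor per level. We include a proof for the recursion at hand, writing $\|W\|_2=(\mathbb EW^2)^{1/2}$.

**Lemma 6.** *For all integers $k,d\ge0$, there is an estimator $Z_{k,d}(S)$ that uses at most $64^k$ transitions and satisfies*
$$\|Z_{k,d}(S)-F_d(S)\|_2\le2\cdot6^d\,2^{-k}.$$

*Proof.* Set $Z_{k,d}=0$ if $k=0$ or $d=0$. Otherwise, let
$$Z_{k,d}(S)=\operatorname{Avg}_{16^k}[X]+\sum_{l=1}^{k-1}\operatorname{Avg}_{16^{k-l}}\Big[\max\{X,Z_{l,d-1}(S')\}-\max\{X,Z_{l-1,d-1}(S')\}\Big].$$
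Here $\operatorname{Avg}_m$ averages $m$ independent copies. Each copy draws its own transition $(X,S')$ from $S$ and makes its recursive calls with fresh randomness.

The error bound is immediate if $k=0$ or $d=0$. Otherwise we use induction on $d$, and put $c=2\cdot6^{d-1}$. The expectations telescope to
$$\mathbb EZ_{k,d}(S)=\mathbb E\max\{X,Z_{k-1,d-1}(S')\},$$
so the bias is at most $2c\,2^{-k}$.

The first average has standard deviation at most $2\cdot4^{-k}\le c\,2^{-k}$. Comparing both recursive calls with $F_{d-1}(S')$ shows that the $l$th bracket has norm at most $3c\,2^{-l}$. The standard deviations of the remaining averages therefore sum to at most
$$\sum_{l<k}4^{-(k-l)}\,3c\,2^{-l}\le3c\,2^{-k}.$$
The total error is at most $6c\,2^{-k}$, as required.

By induction on $k$, the number of transitions is at most
$$16^k+\sum_{l=1}^{k-1}16^{k-l}\big(1+64^l+64^{l-1}\big)\le64^k\Big(\frac14+\frac23\Big)\le64^k .\qquad∎$$

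Take an integer $d=O(L)$ with $d\ge CL$, and let $k=\lceil\log_2(2\cdot6^d/\eta)\rceil$. By (13) and Lemma 6,
$$\|Z_{k,d}(S)-V(S)\|_2\le9\eta.\tag{14}$$
Since $k=O(L)$, this uses $(n/\eta)^{O(1)}$ transitions. Each transition takes time polynomial in the input size and $1/\eta$. Every estimate is an integer combination of support points divided by $16^k$, and has polynomial bit length.

### 4.4 The Approximation Scheme

**Theorem 2.** *For every prophet secretary instance and every $\varepsilon\in(0,1)$, there is a randomized online policy with expected reward at least $(1-\varepsilon)\mathsf{OPT}$. A single algorithm implements it in time polynomial in the input size and $1/\varepsilon$. Moreover, $\mathsf{OPT}$ admits an FPRAS.*

*Proof.* We may assume that $1/\varepsilon$ is an integer and that the values are not all zero. Rescale them so that
$$\sum_i\mathbb EX_i=\kappa:=\frac{\varepsilon}{12n^3}.$$
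Then $V(S)\le\kappa$ for all $S$. Accepting the first arrival shows that $\mathsf{OPT}\ge\kappa/n$.

We first pass to a standard instance. Put
$$\eta=\kappa^2,\qquad m_i=\mathbb E[X_i\mathbf 1\{X_i>2\}],\qquad r_i=\eta+m_i/2\le\kappa .$$
Let $\tilde X_i$ equal 2 with probability $r_i$, and otherwise be distributed as $X_i\mathbf 1\{X_i\le2\}$. Write $\tilde T_i$ and $\tilde V$ for the updates and continuation values of this new instance.

For $0\le z\le\kappa$, let
$$U_i(z)=\mathbb E\max\{X_i\mathbf 1\{X_i\le2\},z\}=T_i(z)-m_i+z\,\mathbb P(X_i>2).$$
Then $0\le U_i(z)\le2\kappa$ and $\tilde T_i(z)=2r_i+(1-r_i)U_i(z)$. Hence
$$|\tilde T_i(z)-T_i(z)|=\big|2\eta+z\,\mathbb P(X_i>2)-r_iU_i(z)\big|\le3\kappa^2 .$$
Updates are 1-Lipschitz, so (1) gives $|\tilde V(S)-V(S)|\le3n\kappa^2$ for all $S$. In particular $\tilde V\le1$, and the new instance is $\eta$-standard.

Let $\hat V(S)$ be the estimator in (14) for the new instance. Then
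$$\|\hat V(S)-V(S)\|_2\le(3n+9)\kappa^2\le\frac{\varepsilon\kappa}{n^2}\le\frac\varepsilon n\,\mathsf{OPT}.\tag{15}$$

The policy runs on the original instance. When a value $x$ arrives and leaves the set $S$, it draws a fresh estimate and accepts if $x\ge\hat V(S)$. If this decision differs from the optimal one, then $|x-V(S)|\le|\hat V(S)-V(S)|$. Writing $W(S)$ for the policy's expected reward from $S$, we therefore have
$$V(S)-W(S)\le\frac\varepsilon n\,\mathsf{OPT}+\max_{i\in S}\big\{V(S\setminus\{i\})-W(S\setminus\{i\})\big\}.$$
Induction gives $W([n])\ge(1-\varepsilon)\mathsf{OPT}$. The policy computes at most $n$ estimates, each in polynomial time.

For the value, use (15) with $S=[n]$ and with $\varepsilon/2$ in place of $\varepsilon$. By Markov's inequality applied to the squared error, the relative error is at most $\varepsilon$ with probability at least $3/4$. Taking the median of independent runs makes the failure probability exponentially small. ∎

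## 5 Concluding Remarks and Future Work

The prophet secretary problem is PSPACE-complete to solve exactly, yet it has a fully polynomial randomized approximation scheme. The low-order digits of the continuation value can carry an arbitrary polynomial-space computation. Its leading digits are determined by a recursion of logarithmic depth.

Three questions remain. Our scheme is randomized, and we do not know whether the optimal value has a deterministic fully polynomial scheme. The degree of our polynomial is large and we have not optimized it, so a practical method would need further ideas. Finally, our hard instances have $O(n)$ support points per item, and we do not know whether PSPACE-hardness persists for supports of constant size.
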